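# Finitely generated fields of characteristic zero are determined by their metabelian Galois groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a field finitely generated over $\mathbb Q$ is determined by the maximal metabelian quotient of its absolute Galois group. More generally, for $m\ge1$, every isomorphism of maximal $(m+1)$-step solvable Galois groups of such fields is induced, on the $m$-step solvable quotients, by a field isomorphism. The loss of one step cannot be avoided. The case of number fields answers two questions of Saïdi and Tamagawa.

## 1. Introduction

For a profinite group $G$, let $G^{[m]}$ be its closed derived series and put $G^m=G/G^{[m]}$. For a field $K$ with absolute Galois group $G_K$, write $G_K^m=\operatorname{Gal}(K_m/K)$.

### Previous results

Neukirch and Uchida [Ne, Uc] proved that a number field is determined by its absolute Galois group. Pop [Po] extended this to infinite finitely generated fields, proving the isomorphism form of Grothendieck's birational anabelian conjecture. The following is known about smaller quotients for number fields.

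- Neither $G_K^1$ (Onabe [On]) nor the maximal two-step nilpotent quotient (Koymans–Pagano [KP]) determines $K$.
- The maximal pro-$\ell$-by-cyclotomic quotient determines $K$ (Karshon–Shusterman [KS]).
- Saïdi and Tamagawa [ST] proved that $G_K^3$ determines $K$, and that an isomorphism at depth $m+3$ comes from a field isomorphism at depth $m$. They asked whether $G_K^2$ determines $K$, and whether $m+3$ can be lowered to $m+i$ with $0\le i<3$ [ST, §0, Questions 1 and 2].
- Mao [Ma, Corollary 3.3] recently lowered $m+3$ to $m+2$ for $m\ge1$. This still requires $G_K^3$ to recover $K$.

In positive transcendence degree there are finite-step results for hyperbolic curves [Mo, Y, MG]. These truncate the geometric fundamental group but retain the whole absolute Galois group of the base field. I know of no earlier result recovering a transcendental finitely generated extension $K$ of $\mathbb Q$ from $G_K^m$, for any $m$.

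The paper [MG] also mentions a 2026 work of Tachihara and Tsujimura on solvable Neukirch–Uchida theorems for number fields. I have not seen it, and cannot exclude an overlap in the number field case.

### New results

**Theorem A.** *Let $K,L$ be fields finitely generated over $\mathbb Q$, let $m\ge1$, and let $\alpha:G_K^{m+1}\to G_L^{m+1}$ be an isomorphism of profinite groups. Let $\alpha_m:G_K^m\to G_L^m$ be the induced map. Then there is a field isomorphism $\sigma:K_m\to L_m$ with $\sigma(K)=L$ and*
$$\alpha_m(g)=\sigma g\sigma^{-1}\qquad(g\in G_K^m).$$
*The restriction $\sigma|_K$ is unique, and $\sigma$ is unique if $m\ge2$. In particular,*
$$G_K^2\cong G_L^2\iff K\cong L.$$

**Theorem B.** *For every $K$ finitely generated over $\mathbb Q$ and every $m\ge1$, some automorphism of $G_K^m$ is not induced by an automorphism of the field $K_m$.*

Thus Question 1 has a positive answer, and for $m\ge1$ the least possible $i$ in Question 2 is $1$. Examples of non-geometric automorphisms at finite depth also appear in [Ma].

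### Method

We follow the strategy that Yamaguchi [Y], building on Nakamura [Na], uses for genus zero curves. He uses the upper layers of a solvable quotient to locate decomposition groups in its lowest layer. These determine the "rigidity invariants" $k(\mu_n,\lambda^{1/n})$, and Kummer theory then recovers the cyclic group $\langle\lambda\rangle$. We apply this rigidity to the values of all functions at all points (§4), and to cyclic Galois modules (§6).

The additional ingredient is Proposition 5.2, which detects local triviality of a cohomology class by its cup products with abelian characters. The vanishing of those products is visible in $G_K^2$. The initial correspondence of valuations is a theorem of Gładki and Marshall [GM].

## 2. Flags and Kummer theory

Throughout, $K$ and $L$ are finitely generated over $\mathbb Q$, $d=\operatorname{trdeg}K$, and $K^\times/n=K^\times/K^{\times n}$. A *model* of $K$ is a smooth integral $\mathbb Q$-variety with function field $K$.

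We use Hilbert's irreducibility theorem freely, including the fact that a Hilbert subset of $K$ contains infinitely many rational numbers [La, Ch. 9]. We also use the solvability of split embedding problems with abelian kernel over Hilbertian fields [FJ, §16.4]:

**(W)** If $E/K$ is finite Galois with group $\Gamma$, then for every prime $\ell$ and every $t\ge1$, the map $G_K\to\Gamma$ lifts to a surjection $G_K\to\mathbb F_\ell[\Gamma]^t\rtimes\Gamma$. In particular, $H^1(E,\mathbb F_\ell)$ contains free $\mathbb F_\ell[\Gamma]$-modules of every finite rank.

For a valuation $w$ of $K$, let $\kappa(w)$ be the residue field and $K_w^h$ a henselization. Let $T_w^n\subset U_w^n$ be the images in $K^\times/n$ of the principal units and of the units. Then $U_w^n/T_w^n=\kappa(w)^\times/n$. If $n$ is invertible in $\kappa(w)$, then $K^\times/n\to (K_w^h)^\times/n$ is onto with kernel $T_w^n$.

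A *geometric flag of length $r$* is a valuation $u$, trivial on $\mathbb Q$, with value group $\mathbb Z^r$ ordered lexicographically and with $\operatorname{trdeg}\kappa(u)=d-r$. Its residue field is finitely generated. We call $u$ a *divisor* if $r=1$ and a *point* if $r=d$. The residue of a unit $f$ is written $f(u)$. A regular system of parameters at a closed point $x$ of a model defines a point $u$ centred at $x$, with $\kappa(u)=\kappa(x)$.

An *arithmetic flag* is a composite $v=\mathfrak p\circ u$, where $u$ is a point and $\mathfrak p\nmid2$ is a finite prime of the number field $\kappa(u)$. Write $p_v$ and $q_v$ for the characteristic and cardinality of $\kappa(v)$, and $D_v\subset G_K^1$ for the decomposition group. Call $v$ *$n$-admissible* if $n\mid q_v-1$. Equivalently, $p_v\nmid n$ and $\mu_n\subset K_v^h$. If $d=0$, the only point is the trivial valuation, and the arithmetic flags are the odd primes.

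**Lemma 2.1.** *Let $E_1,E_2$ be finite Galois extensions of $K$. There are arithmetic flags with arbitrarily large $p_v$ that split completely in $E_1$. If all such flags with $p_v$ sufficiently large split completely in $E_2$, then $E_2\subset E_1$.*

*Proof.* Hilbert's theorem gives a closed point of a model over which the cover defined by $E_1E_2$ is étale with connected fibre. Let $u$ be an associated point. Then $\operatorname{Gal}(E_1E_2/K)$ is the Galois group of the residue extension at $u$, and the decomposition groups of $\mathfrak p\circ u$ are those of $\mathfrak p$. Apply Chebotarev's theorem to $\kappa(u)$. ∎

The next lemma is the form of the rigidity argument of [Y, §2.1] that we need.

**Lemma 2.2.** *Let $n$ be $2$ or a power of $3$, and let $a,b\in K^\times/n$. Suppose that $a\in T_v^n$ implies $b\in T_v^n$ for every $n$-admissible $v$. Then $b\in\langle a\rangle$.*

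*Proof.* Lemma 2.1 gives $K(\mu_n,b^{1/n})\subset K(\mu_n,a^{1/n})$. By Kummer theory, $b\in\langle a\rangle$ in $K(\mu_n)^\times/n$. For these $n$, the map $K^\times/n\to K(\mu_n)^\times/n$ is injective [Y, §2.1]. ∎

**Lemma 2.3.** *An automorphism of an abelian group of finite exponent that preserves every cyclic subgroup is a power map. An automorphism of a profinite abelian group that preserves every open subgroup is $x\mapsto x^\epsilon$ for some $\epsilon\in\widehat{\mathbb Z}$.*

*Proof.* For a finite group $\prod\langle x_i\rangle$, an exponent that works for the element $\prod x_i$ works for each $x_i$. Both statements follow by compactness. ∎

**Lemma 2.4.** *If $\sigma_1,\sigma_2:K\to L$ are distinct embeddings, then $a\mapsto\sigma_1(a)/\sigma_2(a)$ has infinite image in $L^\times/2$. In particular, an embedding is determined by its effect on square classes.*

*Proof.* If the image is finite, we can make it trivial by a finite extension of $L$. Choose $a$ with $\sigma_1a\ne\sigma_2a$. Hilbert's theorem gives $c\in\mathbb Q$ such that $(\sigma_1a+c)(\sigma_2a+c)$ is not a square in $L$. The element $a+c$ gives a contradiction. ∎

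For an $n$-admissible flag $v=\mathfrak p\circ u$, put
$$P_v=U_u^n/T_v^n\ \subset\ (K_v^h)^\times/n.$$
Thus $P_v\cong\kappa(u)_{\mathfrak p}^\times/n\cong(\mathbb Z/n)^2$.

**Lemma 2.5.** *Let $v$ be $n$-admissible and $W/K$ finite. The image of $W^\times$ in $\prod_{w\mid v}(W_w^h)^\times/n$ contains $\prod_{w\mid v}P_w$.*

*Proof.* The extensions $u_j$ of $u$ to $W$ are pairwise incomparable. Hence the intersection of their valuation rings surjects onto $\prod_j\kappa(u_j)$ [EP, §3.2]. The extensions of $v$ are the flags $\mathfrak P\circ u_j$ with $\mathfrak P\mid\mathfrak p$. Apply weak approximation in each $\kappa(u_j)$. ∎

## 3. Square classes

A *Harrison isomorphism* between fields of characteristic $\neq2$ is an isomorphism $\phi$ of their square class groups such that $\phi(-1)=-1$, and such that the quaternion algebra $(a,b)$ splits exactly when $(\phi a,\phi b)$ does. In [GM] this is called an isomorphism of quadratic hyperfields.

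A valuation of $K$ is *Abhyankar* if its rational rank plus the Kronecker dimension of its residue field equals $d+1$. Here Kronecker dimension means absolute transcendence degree, increased by one in characteristic zero. The value group and residue field of such a valuation are finitely generated, and its coarsenings are Abhyankar.

**Theorem 3.1** (Gładki–Marshall [GM, Theorem 7.5 and Proposition 5.4]). *Let $\phi:K^\times/2\to L^\times/2$ be a Harrison isomorphism. Then $\operatorname{trdeg}L=d$. There is a bijection $w\mapsto w'$ between the Abhyankar valuations of $K$ and of $L$ whose residue fields are not finite of characteristic $2$, characterized by*
$$\phi(T_w^2)=T_{w'}^2.$$
*It preserves rational rank and coarsening. If $\kappa(w)$ is infinite, then $\phi(U_w^2)=U_{w'}^2$, and the induced map $\kappa(w)^\times/2\to\kappa(w')^\times/2$ is an isomorphism of quadratic hyperfields.*

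This bijection preserves flags. Indeed, it preserves rank and rational rank, hence the property of having lexicographic value group $\mathbb Z^r$. If $u$ is a point, then $\kappa(u')$ is a global field. It has places of odd residue characteristic, corresponding to those of $\kappa(u)$, so its characteristic is not $2$. A Harrison isomorphism of such global fields matches all places and their local square class groups [PSCL]. A dyadic completion has at least eight square classes, so $\kappa(u')$ is a number field and $u'$ is a point. Taking coarsenings and refinements shows that geometric flags of each length, and arithmetic flags, are preserved.

By the characterization in the theorem, the bijection is also compatible with passage to the residue field of a geometric flag.

Call $\phi$ *characteristic-preserving* if $p_v=p_{v'}$ for all arithmetic flags. The following is a variant of results of Dalla Torre and Smit [Sm]. We give a direct proof.

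**Proposition 3.2.** *A characteristic-preserving Harrison isomorphism $\phi$ between number fields $K,L$ is induced by a field isomorphism.*

*Proof.* Let $N/\mathbb Q$ be a finite Galois extension containing $K$ and $L$. For each embedding $\tau:L\to N$, define
$$\psi_\tau:K^\times/2\to N^\times/2,\qquad a\mapsto a\cdot\tau\phi(a).$$

Suppose that every $\psi_\tau$ has infinite image. Choose $a_\tau\in K^\times$ such that the classes $\psi_\tau(a_\tau)$ are linearly independent, and let $b_\tau\in L^\times$ represent $\phi(a_\tau)$. Chebotarev's theorem gives a prime $\mathfrak P$ with $N_{\mathfrak P}=\mathbb Q_p$, $p$ odd, at which all $a_\tau$ and $\tau b_\tau$ are units and all $a_\tau\cdot\tau b_\tau$ are nonsquares.

Put $v=\mathfrak P\cap K$. Since $v'$ lies over $p$, we have $v'=\tau^{-1}\mathfrak P$ for some $\tau$. For this $\tau$, the units $a_\tau$ and $\tau b_\tau$ are both squares or both nonsquares in $\mathbb Q_p$. Their product is then a square, a contradiction.

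So some $\psi_\tau$ has finite image. Identify $L$ with $\tau L$. For $g\in\operatorname{Gal}(N/L)$, the map $a\mapsto ga/a=g\psi_\tau(a)/\psi_\tau(a)$ has finite image, so $g$ fixes $K$ by Lemma 2.4. Symmetrically, $\operatorname{Gal}(N/K)$ fixes $L$. Thus $K=L$. Since $K^\times/2\to N^\times/2$ has finite kernel, $\phi$ is the identity on a subgroup $V$ of finite index.

If $v'\ne v$, an element of $V$ is a square at $v$ exactly when it is one at $v'$. So $V$ has proper image in the product of the two local square class groups. By weak approximation, $t$ disjoint pairs $\{v,v'\}$ force $V$ to have index at least $2^t$. Hence $v'=v$ for almost all $v$. For each $a$, the class $a\phi(a)$ is therefore a square at almost all primes, and so is trivial. ∎

**Corollary 3.3.** *Let $\phi$ be characteristic-preserving, with $d$ arbitrary. For each point $u$, the residual map of $\phi$ is induced by an isomorphism $\sigma_u:\kappa(u)\to\kappa(u')$. Moreover, $q_v=q_{v'}$ for all arithmetic flags.*

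*Proof.* Apply Proposition 3.2 to the residual map. The characterization of the bijection gives $(\mathfrak p\circ u)'=\sigma_u(\mathfrak p)\circ u'$. ∎

## 4. From Kummer data to fields

A *Kummer datum* from $K$ to $L$ consists of:

- a characteristic-preserving Harrison isomorphism $\phi_2$;
- compatible isomorphisms $\phi_n:K^\times/n\to L^\times/n$, for $n=3,9,27,\dots$, with $\phi_n(T_v^n)=T_{v'}^n$ for all $n$-admissible $v$.

By Corollary 3.3, $v$ is $n$-admissible exactly when $v'$ is. So the inverse of a Kummer datum is a Kummer datum.

**Theorem 4.1.** *In every Kummer datum, $\phi_2$ is induced by a field isomorphism $K\to L$.*

*Proof.* We use induction on $d$. The case $d=0$ is Proposition 3.2, so let $d\ge1$. In this proof $n$ runs over powers of $3$. For a field $F$, put $\widehat F=\varprojlim F^\times/n$, and let $\hat\phi=\varprojlim\phi_n$.

**Step 1. Residue fields.** Let $u$ be a geometric flag. As $v$ runs over the $n$-admissible flags refining $u$, we have
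$$U_u^n=\bigcup_vT_v^n,\qquad T_u^n=\bigcap_vT_v^n.$$
Indeed, $T_u^n\subset T_v^n\subset U_u^n$. The first equality follows from Lemma 2.1, applied to $\kappa(u)(\mu_n,a(u)^{1/n})$ for each unit $a$. The second follows from Lemma 2.2 for $\kappa(u)$, with $a=1$.

Thus $\phi_n$ carries $U_u^n,T_u^n$ onto $U_{u'}^n,T_{u'}^n$, and we obtain a Kummer datum from $\kappa(u)$ to $\kappa(u')$. If $u$ is nontrivial, induction gives an isomorphism $\sigma_u:\kappa(u)\to\kappa(u')$ inducing the residual map of $\phi_2$.

Call $x\in\widehat K$ a *unit at $u$* if it lies in $\varprojlim U_u^n$. It then has a value $x(u)\in\widehat{\kappa(u)}$. For $f\in K^\times$, this condition is equivalent to $u(f)=0$. We have shown that $x$ is a unit at $u$ exactly when $\hat\phi(x)$ is a unit at $u'$.

**Step 2. Values at points.** Let $u$ be a point, and identify $\kappa(u)$ with $\kappa(u')$ by $\sigma_u$. The residual map of $\phi_n$ preserves $T_{\mathfrak p}^n$ for every $n$-admissible prime $\mathfrak p$. By Lemmas 2.2 and 2.3 it is a power map. Passing to the limit gives $\epsilon_u\in\mathbb Z_3^\times$ with
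$$\hat\phi(f)(u')=\sigma_u(f(u))^{\epsilon_u}\qquad\text{whenever }u(f)=0.$$

Whether $2\in T_v^n$ depends only on $q_v$, which equals $q_{v'}$. Lemma 2.2 for $L$ therefore gives $\hat\phi(2)=2^\epsilon$ for some $\epsilon\in\mathbb Z_3$. Evaluating at $u'$ gives $\epsilon_u=\epsilon$ for every $u$. After replacing $\hat\phi$ by $\hat\phi^{1/\epsilon}$, we have
$$\hat\phi(f)(u')=\sigma_u(f(u))\quad\text{in }\widehat{\kappa(u')}\tag{1}$$
for every point $u$ and every $f$ with $u(f)=0$.

**Step 3. Finite support.** Fix $f\in K^\times$. We claim that $\hat\phi(f)$ is a unit at all but finitely many prime divisors of a model $Y$ of $L$. The idea of passing to a cover with few ruled divisors is borrowed from Pop's work [Po].

Let $t_1,\dots,t_d$ be a transcendence basis of $L$, and put $g_i=t_i^3+1$. Shrinking $Y$ discards only finitely many prime divisors. So we may assume that $(t_i):Y\to\mathbb A^d$ is étale and that the $g_i$ are units on $Y$. Choose $f_i\in K^\times$ with $\phi_2(f_i)=g_i$. Let $\tilde X$ be a smooth projective model of $\tilde K=K(\sqrt{f_1},\dots,\sqrt{f_d})$.

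Let $u'$ be a prime divisor of $Y$, let $u$ be the corresponding divisor of $K$, and extend $u$ to a divisor $\tilde u$ of $\tilde K$. Each $f_i$ lies in $U_u^2$, and $\sigma_u$ induces the residual map of $\phi_2$. Hence
$$\kappa(\tilde u)\cong\kappa(u')\bigl(\sqrt{g_1(u')},\dots,\sqrt{g_d(u')}\bigr).$$

This field is not of the form $F(z)$ with $z$ transcendental over $F$. Indeed, the elliptic curve $y^2=t^3+1$ has no nonconstant $F(z)$-points, so all $t_i(u')$ would lie in $F$. But they generate a field of transcendence degree $d-1$, while $F$ would have transcendence degree $d-2$.

By Abhyankar's theorem [Ab; Ko, §VI.1], a divisorial valuation whose centre on a smooth variety has codimension at least two has residue field of the form $F(z)$. So $\tilde u$ is a prime divisor of $\tilde X$. Only finitely many of these have $\tilde u(f)\ne0$, and the claim follows from Step 1.

**Step 4. A power of $x=\hat\phi(f)$ is a function.** The group $\operatorname{Pic}Y$ is finitely generated, by the Mordell–Weil and Néron–Severi theorems. Shrink $Y$ so that $\operatorname{Pic}Y=0$ and $x$ is a unit at every prime divisor of $Y$. Then
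$$x\in\varprojlim\mathcal O(Y)^\times/n.$$
Consequently $x$ is a unit at every point $u'$ centred on $Y$. For all such points, $u(f)=0$ and (1) applies.

Write $\mathcal O(Y)^\times=k^\times\times\Lambda$, where $k$ is the algebraic closure of $\mathbb Q$ in $L$ and $\Lambda$ is free of finite rank. Then $x=cy$ with $c\in\widehat k$ and $y\in\Lambda\otimes\mathbb Z_3$.

The multiplicative group of a number field $\kappa$ is the product of a finite group and a free abelian group. Hence $\kappa^\times\otimes\mathbb Z_3$ injects into $\widehat\kappa$. Applying (1) at one point, with residue field $\kappa$, shows that the image of $c$ lies in $\kappa^\times\otimes\mathbb Z_3$. Taking norms gives $c^{[\kappa:k]}\in k^\times\otimes\mathbb Z_3$. So a positive power $x_1$ of $x$ lies in $\Lambda_1\otimes\mathbb Z_3$, for some finitely generated torsion-free subgroup $\Lambda_1\subset\mathcal O(Y)^\times$.

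Each nontrivial element of $\Lambda_1$ takes a value of infinite order at some closed point of $Y$. By induction on the rank, evaluation at finitely many closed points gives an injection $\Lambda_1\to B=\prod_j\kappa_j^\times$. By (1), the image of $x_1$ in $B\otimes\mathbb Z_3$ comes from $B$. Inside $B\otimes\mathbb Q_3$ we have
$$(\Lambda_1\otimes\mathbb Q_3)\cap(B\otimes\mathbb Q)=\Lambda_1\otimes\mathbb Q.$$
Hence $x^e=g$ for some integer $e\ge1$ and some $g\in\mathcal O(Y)^\times$. Applying (1) again,
$$\sigma_u(f(u))^e/g(u')\ \text{ is a root of unity for every point $u'$ centred on }Y.\tag{2}$$

**Step 5. Construction of the isomorphism.** Fix a model of $L$. Since $L$ is countable, Hilbert's theorem gives closed points $y_1,y_2,\dots$, lying over rational values of $(t_1,\dots,t_d)$, such that:

- every nonempty open subset contains almost all $y_i$;
- every monic irreducible polynomial over $L$ specializes to an irreducible polynomial over $\kappa(y_i)$ for almost all $i$;
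- the degrees $[\kappa(y_i):\mathbb Q]$ are bounded.

Choose points $u_i'$ centred at $y_i$ with residue fields $\kappa(y_i)$. Let $\mathcal F$ be a nonprincipal ultraproduct of these fields. Evaluation embeds $L$ in $\mathcal F$, and $L$ is algebraically closed in $\mathcal F$ by the second property.

By Step 4, each $f\in K^\times$ is a unit at almost all $u_i$. So
$$\sigma(f)=\bigl(\sigma_{u_i}(f(u_i))\bigr)_i$$
defines a ring homomorphism $K\to\mathcal F$. The roots of unity in the fields $\kappa(y_i)$ have bounded order. Thus (2) shows that a positive power of $\sigma(f)$ lies in $L$, and hence $\sigma(K)\subset L$.

If $b\in L^\times$ represents $\phi_2(f)$, then $\sigma_{u_i}(f(u_i))/b(u_i')$ is a square for almost all $i$. So $\sigma(f)/b$ is a square in $\mathcal F$, hence in $L$. Thus $\sigma$ induces $\phi_2$.

The inverse datum gives an embedding $L\to K$ inducing $\phi_2^{-1}$. By Lemma 2.4, it is inverse to $\sigma$. ∎

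## 5. The metabelian case

Let $n$ be a prime power and $N$ a finite $G_K$-module killed by $n$. For $c\in H^1(K,N)$, put
$$c^\perp=\{\chi\in H^1(K,\mathbb Z/n):\chi\cup c=0\text{ in }H^2(K,N)\}.$$
We say that a class *vanishes at $v$* if its restriction to $K_v^h$ is zero.

For $N=\mathbb F_2$, the next observation is familiar from the work of Mináč and Spira [MS].

**Lemma 5.1.** *Suppose that $G_K$ acts on $N$ through $G_K^1$. Then $H^1(K,N)=H^1(G_K^2,N)$. Moreover, $\chi\in c^\perp$ if and only if $\chi\cup c=0$ in $H^2(G_K^2,N)$.*

*Proof.* A $1$-cocycle restricts to a homomorphism on $G_K^{[1]}$, so it factors through $G_K^2$. If $\chi\in c^\perp$, there is a continuous cochain $f$ on $G_K$ with
$$\chi(g)\,gc(h)=gf(h)-f(gh)+f(g).$$
For $g\in G_K^{[1]}$ this reads $f(gh)=f(g)+f(h)$. So $f$ is a homomorphism on $G_K^{[1]}$, vanishes on $G_K^{[2]}$, and factors through $G_K^2$. The converse follows by inflation. ∎

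**Proposition 5.2.** *Let $v$ be $n$-admissible, and let $S$ be the image of $c^\perp$ in $H^1(K_v^h,\mathbb Z/n)$.*

1. *If $c$ vanishes at $v$, then $S$ contains a subgroup isomorphic to $(\mathbb Z/n)^2$.*
2. *The converse holds if $N$ is free over $\mathbb Z/n$ and $G_{K_v^h}$ acts trivially on $N$.*

*Proof.* Put $H=K_v^h$. Fix a primitive $n$-th root of unity in $H$, and use it to identify characters with Kummer classes.

(1) There is a finite extension $W/K$ inside $H$, containing $\mu_n$, with $c|_W=0$. For $z\in W^\times/n=H^1(W,\mathbb Z/n)$, the projection formula gives
$$\operatorname{cor}_{W/K}(z)\cup c=\operatorname{cor}_{W/K}(z\cup c|_W)=0.$$
The inclusion $W\subset H$ defines an extension $w_1$ of $v$ with $W_{w_1}^h=H$. By Lemma 2.5, we can choose $z$ equal to any given element of $P_{w_1}$ at $w_1$, and trivial at all other $w\mid v$. Since $W\otimes_KH=\prod_{w\mid v}W_w^h$, the restriction of $\operatorname{cor}_{W/K}(z)$ to $H$ is the given element. Hence $S\supset P_{w_1}\cong(\mathbb Z/n)^2$.

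(2) Let $n=\ell^s$, and suppose that $c|_H\ne0$. Some multiple of some coordinate of $c|_H$ has order $\ell$. Since $H^\times/n\cong(\mathbb Z/n)^{d+2}$, this element is the class of $a^{n/\ell}$ with $a\notin H^{\times\ell}$. For $b\in S$, the symbol $(b,a^{n/\ell})_n=(b,a)_\ell$ vanishes. So $b$ is a norm from $H'=H(a^{1/\ell})$.

The extension $H'/H$ has degree $\ell\neq p_v$, so it is unramified or totally ramified. Principal units are $\ell$-th powers, and the residue fields are finite. Thus in both cases $H'^\times/H^\times H'^{\times\ell}$ is cyclic. Consequently the norms from $H'$, and hence $S$, have cyclic image in $H^\times/\ell$.

A subgroup $(\mathbb Z/n)^2$ of $H^\times/n$ is a direct summand, so its image in $H^\times/\ell$ is not cyclic. Thus $S$ contains no such subgroup. ∎

Now let $\alpha:G_K^2\to G_L^2$ be an isomorphism. A $G_K^1$-module $N$ becomes a $G_L^1$-module through $\alpha$. By Lemma 5.1, we get isomorphisms $\alpha_*:H^1(K,N)\to H^1(L,N)$ with $\alpha_*(c^\perp)=(\alpha_*c)^\perp$.

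**Corollary 5.3.** *Let $v,v'$ be $n$-admissible flags of $K,L$. Suppose that $\alpha_*$ matches the $\mathbb Z/n$-valued characters vanishing at $v$ with those vanishing at $v'$. Let $N$ be a finite $G_K^1$-module, free over $\mathbb Z/n$, on which $D_v$ acts trivially. If $c\in H^1(K,N)$ and $\alpha_*c$ vanishes at $v'$, then $c$ vanishes at $v$.*

*Proof.* The groups $S$ attached to $(c,v)$ and $(\alpha_*c,v')$ are isomorphic. Apply Proposition 5.2(1) over $L$ and Proposition 5.2(2) over $K$. ∎

### Proof of Theorem A for $m=1$

**Step 1. Flags.** Let $\phi_2:K^\times/2\to L^\times/2$ be $\alpha_*$ for $N=\mathbb F_2$. It preserves the splitting of quaternion algebras in both directions.

Put $e=-\phi_2(-1)$. The identity $(a,-a)=0$, used in both fields, gives $(b,e)=0$ for all $b\in L^\times$. By Proposition 5.2(2), $e$ vanishes at every arithmetic flag. By Lemma 2.2, $e=1$. So $\phi_2$ is a Harrison isomorphism, and §3 gives a bijection $v\mapsto v'$ of arithmetic flags.

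**Step 2. Decomposition groups.** We show that $\alpha_1(D_v)=D_{v'}$.

Let $E/K$ be a finite abelian extension in which $v$ splits completely. Let $E'/L$ correspond to it under $\alpha$, and identify both Galois groups with $\Delta$. By symmetry, it suffices to show that $v'$ splits completely in $E'$.

Take $N=\operatorname{Map}(\Delta,\mathbb F_2)$. By Shapiro's lemma, $\alpha_*$ identifies $E^\times/2$ and $E'^\times/2$ as $\Delta$-modules. Call this module $X$, and consider the localization maps
$$\lambda:X\to\prod_{w\mid v}(E_w^h)^\times/2,\qquad \lambda':X\to\prod_{w\mid v'}(E_w'^{\,h})^\times/2.$$
Since $\phi_2(T_v^2)=T_{v'}^2$, Corollary 5.3 gives $\ker\lambda'\subset\ker\lambda$.

Suppose that the image of $D_{v'}$ in $\Delta$ contains $s\ne1$. Then $v'$ has at most $|\Delta|/2$ extensions to $E'$, and $s$ fixes each of them. For $b\in E'^\times$, the element $s(b)/b$ is a unit at each extension. The units of each henselization have just two square classes. Therefore
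$$\dim\lambda((s-1)X)\le\dim\lambda'((s-1)X)\le|\Delta|/2.$$

On the other hand, $\Delta$ permutes the extensions of $v$ simply transitively. By Lemma 2.5, $\lambda(X)$ contains $\prod_{w\mid v}P_w\cong\mathbb F_2[\Delta]^2$. Therefore
$$\dim\lambda((s-1)X)\ge2|\Delta|\Bigl(1-\frac1{\operatorname{ord}s}\Bigr)\ge|\Delta|.$$
This is a contradiction.

**Step 3. Residue characteristics.** If $\ell\ne p_v$, every homomorphism $G_{K_v^h}\to\mathbb Z_\ell$ is unramified, because Frobenius acts on tame inertia by $q_v$. So $\operatorname{Hom}(D_v,\mathbb Z_\ell)$ has rank at most one.

For $\ell=p_v$ the rank is at least two. Indeed, the unramified $\mathbb Z_\ell$-extension of $K_v^h$ and the $\mathbb Z_\ell$-extension inside $K_v^h(\mu_{\ell^\infty})$ are distinct, and both lie in $K_v^h(\mu_\infty)\subset K_v^hK_1$.

Thus the group $D_v$ determines $p_v$. By Step 2, $\phi_2$ is characteristic-preserving. Corollary 3.3 gives $q_v=q_{v'}$.

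**Step 4. The cyclotomic character.** Let $\omega_K:G_K^1\to\widehat{\mathbb Z}^\times$ be the cyclotomic character, which has open image. Put $\psi=\omega_L\circ\alpha_1$.

Modulo any integer prime to $p_v$, both $\omega_K(D_v)$ and $\psi(D_v)$ are generated by $q_v$. By Lemma 2.1, $\omega_K^{-1}(V)=\psi^{-1}(V)$ for every open subgroup $V\subset\widehat{\mathbb Z}^\times$. So the two characters have the same kernel and image, and differ by an automorphism of the image preserving all open subgroups. Lemma 2.3 gives $\psi=\omega_K^\epsilon$ with $\epsilon\in\widehat{\mathbb Z}$.

We show that $\epsilon=1$ by a weight argument, in the spirit of [Y, §§1.3–1.4]. Suppose that $\epsilon_\ell\ne1$ for some prime $\ell$. Let $T$ be $\mathbb Z_\ell$ with $G_K$ acting through the $\mathbb Z_\ell^\times$-component of $\psi$. Continuous $1$-cocycles factor through the metabelian quotients, so
$$H^1(K,T)\cong H^1(L,\mathbb Z_\ell(1)).$$
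The right side surjects onto the infinite group $L^\times/\ell$. Hence it is not finitely generated over $\mathbb Z_\ell$.

Choose an integral scheme $\mathcal X$, smooth and of finite type over $\mathbb Z[1/\ell]$, with function field $K$. At a point of codimension one, a cocycle with values in $T$ restricts on inertia to a homomorphism $\mathbb Z_\ell(1)\to T$, equivariant for the decomposition group. The $\ell$-adic cyclotomic character of the finitely generated residue field has open image. Since $\epsilon_\ell\ne1$, this homomorphism is zero.

Purity of the branch locus now gives $H^1(K,T)=H^1(\pi_1(\mathcal X),T)$. This module is finitely generated, because $H^1(\mathcal X,T/\ell)$ is finite. The contradiction proves $\psi=\omega_K$.

**Step 5. Conclusion.** By Step 4, we can identify the modules $\mathbb Z_3(1)$ of $K$ and $L$ equivariantly. Taking $N=\mu_n$ gives compatible isomorphisms $\phi_n:K^\times/n\to L^\times/n$ for $n=3^s$.

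If $v$ is $n$-admissible, then $D_v$ and $D_{v'}$ act trivially on $\mu_n$. Step 2 and Corollary 5.3, applied to $\alpha$ and $\alpha^{-1}$, give $\phi_n(T_v^n)=T_{v'}^n$. So we have a Kummer datum. By Theorem 4.1, an isomorphism $\sigma:K\to L$ induces $\phi_2$.

Extend $\sigma$ to $K_2\to L_2$ and use it to identify these fields. Now $\phi_2$ is the identity, so $v'=v$ and $\alpha_1(D_v)=D_v$ for all $v$. By Lemma 2.1, $\alpha_1$ preserves every open subgroup of $G_K^1$. By Lemma 2.3, it is a power map. It preserves $\omega_K$, whose image contains a copy of $\mathbb Z_\ell$ for every $\ell$. So the exponent is $1$, and $\alpha_1$ is the identity.

Finally, $\alpha_1$ determines $\phi_2$, so $\sigma|_K$ is unique by Lemma 2.4. ∎

## 6. Proof of Theorem A for $m\ge2$

**Step 1. Reduction to a cocycle.** Let $F\subset K_{m-1}$ be finite Galois over $K$, and let $F'\subset L_{m-1}$ correspond to it. Since $F_2\subset K_{m+1}$, the map $\alpha$ induces an isomorphism $G_F^2\to G_{F'}^2$. Section 5 gives an isomorphism $\sigma_F:F\to F'$.

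The maps $\alpha_*$ on square classes commute with restriction and with the Galois actions. By Lemma 2.4, the $\sigma_F$ are therefore compatible and equivariant. They combine to an equivariant isomorphism $K_{m-1}\to L_{m-1}$.

Extend it to $K_{m+1}\to L_{m+1}$ and identify these fields. Then $K=L$, and $\alpha$ induces the identity on $G_K^{m-1}$ and on $G_F^1$ for every $F$ as above. Put $M=\operatorname{Gal}(K_m/K_{m-1})$. The formula
$$z(\gamma)=\alpha_m(\gamma)\gamma^{-1}$$
defines a cocycle $G_K^m\to M$. It suffices to show that $z$ is a coboundary.

Let $E\subset K_m$ be finite Galois over $K$, and put
$$\Gamma=\operatorname{Gal}(E/K),\qquad F=E\cap K_{m-1},\qquad\Delta=\operatorname{Gal}(E/F).$$
The group $\Delta$ is the image of $M$, so it is abelian. Hence $E\subset F_1$, and $\alpha$ preserves $\operatorname{Gal}(K_{m+1}/E)$. Let $z_E$ be the image of $z$ with values in $\Delta$.

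Fix a prime $\ell$, and assume for now that $\mu_\ell\subset E$. Then $\mu_\ell\subset F$. On $X=H^1(E,\mathbb F_\ell)$, the map $\alpha$ induces an automorphism $\Phi$ satisfying $\Phi\gamma=\alpha(\gamma)\Phi$ for $\gamma\in\Gamma$. Put $R=\mathbb F_\ell[\Delta]$.

**Step 2. Rigidity for cyclic modules.** We claim that $\Phi x\in Rx$ for every $x\in X$.

Let $E_x/E$ be the extension cut out by the characters in $Rx$. It is Galois over $F$. An arithmetic flag $v$ of $F$ splits completely in $E_x$ exactly when it splits completely in $E$ and the class
$$x\in H^1(F,\operatorname{Map}(\Delta,\mathbb F_\ell))$$
vanishes at $v$.

Since $\alpha$ is the identity on $G_F^1$, Corollary 5.3 applies to $\alpha^{\pm1}$ with $v'=v$, whenever $v$ splits completely in $E$ and $p_v\ne\ell$. So the same flags with $p_v\ne\ell$ split completely in $E_x$ and in $E_{\Phi x}$. Lemma 2.1 gives $E_x=E_{\Phi x}$, which proves the claim.

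**Step 3. A group ring element.** We use an auxiliary free module, a device going back to Uchida [Uc]. By (W), $X$ has a submodule $X_0\cong\mathbb F_\ell[\Gamma]$ and an element $y$ such that $Ry$ is free of rank one and $Ry\cap X_0=0$.

Write $\Phi y=\rho y$ with $\rho\in R$. For $x\in X_0$, write $\Phi(x+y)=\rho'(x+y)$. Then
$$\Phi x-\rho'x=(\rho'-\rho)y\in X_0\cap Ry=0.$$
So $\rho'=\rho$, and $\Phi$ acts on $X_0$ as $\rho$. It follows that
$$\alpha(\gamma)\rho\gamma^{-1}=\rho\qquad(\gamma\in\Gamma).$$
Also $\rho$ has nonzero augmentation, since $\Phi$ does not kill the nonzero $\Gamma$-invariant vectors of $X_0$.

**Step 4. The cocycle is trivial.** The coefficients of $\rho$ are constant on the orbits of the following action of $\Gamma$ on $\Delta$:
$$\gamma*\delta=\alpha(\gamma)\delta\gamma^{-1}=z_E(\gamma)\cdot{}^\gamma\delta.$$
Their sum is nonzero in $\mathbb F_\ell$, so some orbit has size $t$ prime to $\ell$. If $\pi$ is the product of the elements of this orbit, then $\pi=z_E(\gamma)^t\cdot{}^\gamma\pi$. Hence the class of $z_E$ in $H^1(G_K^m,\Delta)$ has order prime to $\ell$.

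For arbitrary $E$, the cocycle $z_E$ is the image of $z_{E(\mu_\ell)}$. So its class has order prime to every $\ell$, and is zero. By compactness, there is $\delta\in M$ with $z(\gamma)=\delta\cdot{}^\gamma\delta^{-1}$ for all $\gamma$. Thus $\alpha_m(\gamma)=\delta\gamma\delta^{-1}$, which proves existence.

**Step 5. Uniqueness.** Let $\tau$ be an automorphism of $K_m$ commuting with $G_K^m$. It preserves each $F$ as in Step 1, and acts trivially on $H^1(F,\mathbb F_2)=F^\times/2$. By Lemma 2.4, it fixes $F$ pointwise. So $\tau\in M$.

Let $\xi\in H^1(F,\mathbb Z/n)$, with $n$ a prime power. Choose an $n$-admissible flag $v$ of $K$ that splits completely in the Galois closure over $K$ of the extension of $F$ cut out by $\xi$. Apply Proposition 5.2(1) to the class corresponding to $\xi$ under Shapiro's lemma. We obtain $\chi\in H^1(K,\mathbb Z/n)$ such that $\chi|_F\cup\xi=0$ and $\chi$ is surjective on $G_{K_v^h}\subset G_F$.

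Write $\chi(g)\xi(h)=f(g)+f(h)-f(gh)$ on $G_F$. Since $\chi$ kills $G_K^{[m-1]}$, the proof of Lemma 5.1 shows that $f$ factors through $\operatorname{Gal}(K_m/F)$. The equality $f(g\tau)=f(\tau g)$ gives
$$\chi(g)\xi(\tau)=\chi(\tau)\xi(g)=0\qquad(g\in G_F).$$
So $\xi(\tau)=0$. Thus $\tau$ fixes every $F_1$, and these fields exhaust $K_m$. Hence $\tau=1$. ∎

## 7. Proof of Theorem B

For $m=1$, inversion on $G_K^1$ does not preserve the cyclotomic character. So it is not induced by a field automorphism.

Let $m\ge2$, and put $G=G_K^m$, $M=G^{[m-1]}$ and $Q=G/M$. Let $Z$ be the pro-$2$ part of the abelian normal subgroup $Q^{[m-2]}$. It is nontrivial, because by (W) the group $G_K$ has finite $2$-group quotients of arbitrarily large derived length. Choose a finite quotient $\Gamma$ of $Q$ in which $Z$ has nontrivial image, a prime $\ell>|\Gamma|+1$, and a primitive root $e$ modulo $\ell$.

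Let $M_\ell$ be the pro-$\ell$ part of $M$, and put $P=[Z,M_\ell]$. By coprime action, $M_\ell=M_\ell^Z\times P$ and $P^Z=1$. So $P$ is a direct summand of the $Q$-module $M$, and $H^2(Q,P)=0$. It follows that $G\cong P\rtimes(G/P)$. Let $\theta$ be the automorphism that is the $e$-th power map on $P$ and the identity on a complement.

Suppose that a field automorphism $\tau$ induces $\theta$. Then $\tau$ preserves $K$. Since $\theta$ is trivial on $G^1$, Lemma 2.4 shows that $\tau\in G$.

By (W), $G$ surjects onto $V\rtimes\Gamma$ with $V=\mathbb F_\ell[\Gamma]$, and the image of $M$ lies in $V$. Put $V_1=[Z,V]$. This is nonzero, and $[Z,V_1]=V_1$. The image of $G^{[m-2]}$ is normal and contains lifts of the image of $Z$. So it contains $V_1$, and its derived subgroup contains $[Z,V_1]=V_1$. Thus the image of $M$ contains $V_1$, and $P$ maps onto $V_1$.

Therefore $\tau$ acts on $V_1$ as multiplication by $e$. This action factors through $\Gamma$, so $e^{|\Gamma|}\equiv1\pmod\ell$. That contradicts $\ell-1>|\Gamma|$. ∎
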